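# The concordance stable range of a smooth $d$-manifold is at least $d-5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stabilisation map $C(M)\to C(M\times I)$ of smooth concordance spaces is $(d-5)$-connected for every compact manifold $M$ of dimension $d\ge 6$. The previous general bound, due to Igusa, was about $d/3$. The main step is to show that the functions on $M\times I$ whose critical points have index at most three form a weakly contractible space.

## 1. Introduction

Let $M$ be a compact smooth $d$-manifold and $I=[0,1]$. Let $C(M)$ be the group of diffeomorphisms of $M\times I$ that are the identity near $M\times 0\cup\partial M\times I$. The *concordance stable range* $\phi(M)$ is the largest $k$ such that all the stabilisation maps $C(M\times I^m)\to C(M\times I^{m+1})$, $m\geq 0$, are $k$-connected. It is the range in which surgery and algebraic $K$-theory describe diffeomorphism groups.

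**Previous results.** Building on ideas of Hatcher, Igusa [Ig2] proved
$$\phi(M)\ge \min\big(\lfloor (d-7)/2\rfloor,\ \lfloor (d-4)/3\rfloor\big).$$
To our knowledge this has remained the best general lower bound. More is known about the rational analogue $\phi_{\mathbb Q}\ge\phi$ for special manifolds.

* For $d\ge10$, $\phi_{\mathbb Q}=d-4$ for discs (Krannich–Randal-Williams [KR]) and for simply connected spin manifolds (Goodwillie–Krannich–Kupers [GKK]).
* For connected spin manifolds with $d\ge6$, the preprint of Lobo Fernandes and Muñoz-Echániz [LM] gives $\phi_{\mathbb Q}=d-5$ if $\pi_1M=\mathbb Z$, and $\phi_{\mathbb Q}\le d-5$ if $H^1(M;\mathbb Q)\neq0$.

The question of the true size of $\phi$ goes back to [Ha] and [Ig2]. As [KR] points out, its exact value was not known for any manifold.

**Theorem A.** *For every compact smooth manifold $M$ of dimension $d\ge6$, the map $C(M)\to C(M\times I)$ is $(d-5)$-connected. Hence $\phi(M)\ge d-5$.*

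This is an integral statement, with no hypothesis on the fundamental group or the tangent bundle.

**Corollary.** *Let $d\ge6$.*

1. *$\pi_jC(M)\cong\pi_{j+2}\mathrm{Wh}^{\mathrm{Diff}}(M)$ for $j\le d-6$, by the stable parametrised $h$-cobordism theorem [WJR].*
2. *The Weiss–Williams map $\widetilde{\mathrm{Diff}}(M)/\mathrm{Diff}(M)\to\Omega^\infty(\mathbf H^s(M)_{hC_2})$, which is $(\phi(M)+1)$-connected [WW], is $(d-4)$-connected.*
3. *With the upper bound of [LM], $\phi(M)=d-5$ for every connected spin manifold with $H^1(M;\mathbb Q)\ne0$, for example $T^d$ and $S^1\times D^{d-1}$.*

So by [LM], Theorem A is optimal. Independently of [LM], the result of [KR] shows that for $d\ge 10$ it can be improved by at most one. We do not decide between $d-5$ and $d-4$ for discs.

Define the *index* of a possibly degenerate critical point to be the number of **non-positive** eigenvalues of its Hessian. A function *has index $\le n$* if all its critical points do. This is an open condition.

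**Theorem B.** *Let $d\ge5$. Consider smooth functions $M\times I\to I$ that agree with the projection near the boundary and map $M\times(0,1)$ to $(0,1)$. Those of index $\le3$ form a weakly contractible space.*

Igusa's framed function theorem [Ig1] controls the singularity types in a family with a bounded number of parameters. Lurie [Lu] and Eliashberg–Mishachev [EM] removed that bound. Theorem B is a counterpart for indices. The Hatcher–Igusa two-index theorem controls indices for a bounded number of parameters, whereas Theorem B allows any number.

The plan of trading handles and then destabilising is that of Hatcher and Igusa. The new ingredient is the trading argument of §§2–3. It replaces one surgery datum by many disjoint, locally defined ones, an idea borrowed from [MW] and [GR].

**Standard results used.** We use transversality, isotopy extension, the Morse lemma with parameters, and the following.

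* **(T)** In a generic family of functions with finitely many parameters, all critical points are isolated. Indeed, non-isolated critical points have infinite codimension [To].
* **(CS)** At a zero of a smooth vector field there is a locally invariant $C^2$ manifold tangent to the sum of the generalised eigenspaces with real part $\le0$ [Ke].
* **(H)** A smooth concordance of a submanifold of codimension $\ge3$ can be straightened by an ambient isotopy fixed on the bottom and sides [Hu].
* **(M)** Rearrangement of Morse critical points, and cancellation of a pair joined by a single transverse trajectory, are realised by paths of functions. The only degenerate points on these paths are the deaths of the cancelled pairs [Mi], [La].

**Lemma 1.** *Let $\Delta\subset M\times I$ be a neatly embedded disc of codimension $\ge3$ with boundary in $\operatorname{int}M\times1$. An ambient isotopy, fixed near $M\times0\cup\partial M\times I$, takes $\Delta$ to a standard hemisphere in a coordinate half-ball.*

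*Proof.* Join the centre of $\Delta$ to $M\times0$ by an arc, and enlarge a collar of $M\times0$ along this arc. After an isotopy, $\Delta$ meets $M\times[0,\frac12]$ in a small standard cap. The rest of $\Delta$ is a concordance of a sphere of codimension $\ge3$. Apply (H). ∎

## 2. Chimneys

In §§2–3, $d\geq5$ and $W=M\times\mathbb R$, with last coordinate $t$. Let $B\subset\mathbb R^k$ be the open unit ball. A *family* is a smooth function $f:\bar B\times W\to\mathbb R$ with $f=t$ for large $|t|$ and $\partial_tf>0$ along $\partial W$. Critical points, vector fields and embeddings are understood fibrewise over $B$. All changes take place over compact subsets of $B$.

**Proposition 2.** *Let $4\le n\le d+1$. A family of index $\le n$, which has index $<n$ over $\partial B$, can be changed to a family of index $<n$.*

This implies Theorem B. Extend a sphere of functions of index $\le3$ by $t$ outside $M\times I$, fill it in by any family, and apply Proposition 2 for $n=d+1,\dots,4$. Make the result equal to $t$ near $\partial W$ by convex interpolation, using a cut-off function on $M$. Finally, rescale a large interval to $I$ in both source and target. On the original sphere this rescaling is a homotopy.

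Fix $n$ and put $i=d+1-n$. Call a critical point *bad* if its index is $n$. The bad points form a compact set $Z\subset B\times W$.

### Functions of $n$ variables

Let $U\to B$ be a submersion with $n$-dimensional fibres. Let $g:U\to\mathbb R$ have compact bad set $Z(g)$. Here a critical point is bad when its Hessian is negative semidefinite. A *box* is a subset $O\times Q$ of a fibre-preserving chart, where $O\subset B$ and $Q\subset\mathbb R^n$ are products of compact intervals.

**Lemma 3.** *(a) Suppose the interiors of finitely many boxes $O_j\times Q_j$ cover $Z(g)$. Let $m_j$ be the maximum of $g$ on the $j$th box, let $Q_j'\subset\operatorname{int}Q_j$ be a cube, and let $\eta>0$. There is $g'\ge g$, equal to $g$ outside a compact subset of the union of the interiors, such that*
$$Z(g')\subset\textstyle\bigcup_j\operatorname{int}(O_j\times Q_j').$$
*At each point of the boxes, $g'<m_j+\eta$ for some box containing that point.*

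*(b) Suppose $Z(g)\subset\operatorname{int}(O\times Q)$, and $\min_{O\times a}g>\max_{Z(g)}g$ for some $a\in\operatorname{int}Q$. Then a change supported in the interior of the box removes all bad points.*

*Proof.* On the interior of a box, put $\psi=\ell+\epsilon(\psi_1(b)+\psi_2(x))$. Here $\ell$ is a constant, $\psi_1,\psi_2\le0$ tend to $-\infty$ at the boundary, and the only critical point of $\psi_2$ is a chosen point $a$. Take a smooth $\theta$ with $\theta(u)=\max(u,0)$ for $|u|\ge1$ and $\theta''>0$ on $(-1,1)$. Form the regularised maximum
$$g_\delta=g+\delta\,\theta\big((\psi-g)/\delta\big).$$
We claim that, as $\delta\to0$, its bad points in the box accumulate only on
$$\big(Z(g)\cap\{g\ge\psi\}\big)\ \cup\ \big((O\times a)\cap\{\psi\ge g\}\big).\tag{1}$$

Only a limit point with $g=\psi$ and $d\psi\neq0$ needs discussion. At the approximating bad points, with $s=\theta'$, we have
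$$(1-s)\,dg+s\,d\psi=0,\qquad (1-s)\operatorname{Hess}g+s\operatorname{Hess}\psi+\delta^{-1}\theta''\,\big(d(\psi-g)\big)^2\le0 .$$
Assume $s\to s_0$. The equation shows that $s_0<1$ and that $d(\psi-g)\ne0$ at the limit. If $s_0>0$, then $\theta''$ stays away from zero, which contradicts the inequality. So $s_0=0$, and the limit is bad for $g$. This proves the claim.

For (b), choose $\ell$ strictly between the two given values and $\epsilon$ small. Then (1) is empty.

For (a), order the boxes so that $m_j$ is nondecreasing. Choose compact sets $A_j$ in their interiors such that the sets $\operatorname{int}A_j$ cover $Z(g)$. Treat the boxes in turn. On the $j$th box the current function is less than $m_j+\eta$. Choose $a\in\operatorname{int}Q_j'$, $\ell<m_j+\eta$ and $\epsilon$ so that $\psi$ exceeds the current function on $A_j$. By (1), for small $\delta$ the new bad set lies in
$$\textstyle\bigcup_{l\le j}\operatorname{int}(O_l\times Q_l')\ \cup\ \bigcup_{l>j}\operatorname{int}A_l .\qquad∎$$

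### Tubes, chimneys and guides

A *tube* is an open subset of $B\times\operatorname{int}W$, identified with a neighbourhood of the zero section in a Euclidean $\mathbb R^i$-bundle over some $U$ as above, on which
$$f=g(x)+|y|^2.$$
In a tube, a change from $g$ to $g'$ is realised by
$$f'=f+\chi(|y|^2)(g'-g),\tag{2}$$
where $\chi$ is a cut-off equal to $1$ near $0$. If $|\chi'|\,|g'-g|<1$, then $f'$ still increases radially in $y$. Its critical points in the tube are then those of $g'$, with the same indices.

A *chimney* is a proper embedding $O\times Q\times\mathbb R^i\to B\times\operatorname{int}W$ with closed image in $B\times W$, satisfying the following condition. On each *leaf* $\{(b,x)\}\times\mathbb R^i$, the function $f$ tends to $+\infty$ and has exactly one critical point, a nondegenerate minimum. This condition survives compactly supported $C^2$-small changes of $f$.

The leaf minima form the *core*. The Morse lemma and a leafwise gradient flow reparametrise the leaves so that $f=g+|y|^2$. In a chimney, $\chi$ can decrease as slowly as we like. So **Lemma 3 can always be applied to the core of a chimney, and the chimney remains a chimney.**

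Finitely many disjoint chimneys *carry* $Z$ if their interiors cover $Z$. After shrinking them slightly, we may assume that they extend over slightly larger boxes, so that their union lies in a tube.

Let $A$ be a closed subset of $B\times W$ lying in a tube, with $U_0=A\cap U$ compact. A *guide* for $A$ is a vector field $X$ with these properties.

* $X$ is tangent to $\partial W$, and $Xt=1$ for large $|t|$.
* Its zero set is $\Sigma=U_0\cup\operatorname{Crit}f$, and $Xf>0$ elsewhere.
* On $A$ it is a positive multiple of the radial field $y\,\partial_y$.
* Near $U_0$, we have $X|y|^2>0$ where $y\neq0$. Near each other zero there is a $C^2$ fibrewise submersion $y$ to some $\mathbb R^{i'}$, $i'\ge i$, with the same property.

We call the manifolds $\{y=0\}$ *carriers*. They are tangent to $X$ and have fibre dimension $\le n$.

Guides exist. Take a gradient of $f$ that splits as $\nabla g+2y\,\partial_y$ near $A$. Multiply the first summand by a nonnegative function that vanishes exactly on $A$ and equals $1$ outside a small neighbourhood. Then adjust the field near $\partial W$ and at infinity. At a zero where the splitting is not available, let $y$ define the manifold given by (CS) in $B\times W$. Then $Xy=Ly$ for a continuous matrix $L$. After a linear change of $y$, the matrix $L$ is positive diagonal at the zero, as required. We write $\varphi_r$ for the flow of $X$.

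**Lemma 4.** *After changing $f$, keeping its index $\le n$, finitely many chimneys carry $Z$.*

*Proof.* By (T), assume that the fibrewise critical sets are finite over a neighbourhood of the projection of $Z$. Extend the positive eigenspaces along $Z$ to an $i$-plane field $E$. Near $Z$, the set $U=\{df|_E=0\}$ is a submanifold complementary to $E$. The Morse lemma gives a tube about $U$. Let $U_0$ be a compact neighbourhood of $Z$ in $U$. Take a guide for $A=\{x\in U_0,\ |y|\le\epsilon\}$.

Call $x\in\operatorname{int}U_0$ *free* if all the radial orbits leaving $x$ escape to $t=+\infty$. This is an open condition. We check that it is dense in each fibre.

The limit set of a non-escaping orbit either lies in $U_0$ or is a single critical point. Along the orbit, $|y|$ is eventually nondecreasing and tends to $0$. So the orbit eventually lies in a carrier. In a fixed fibre, these orbits therefore lie in countably many manifolds of dimension $\le n$ tangent to $X$. Such manifolds meet $\{|y|=\epsilon\}$ in dimension $\le n-1$. Hence the non-free points have measure zero.

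Fix $\chi$ supported in $[0,\epsilon^2)$. Cover $Z$ by the interiors of boxes in $\operatorname{int}U_0$ on which the oscillation of $g$ is less than $1/\max|\chi'|$. Treat these boxes in turn. Replace $O\times Q$ by finitely many boxes $O_j\times Q$, with $O_j\subset O$ small, so that $Z$ remains covered. By density and openness we can do this so that there are distinct points $a_j\in\operatorname{int}Q$ for which $O_j\times a_j$ is free and misses all the sections chosen earlier.

Thicken the sections to disjoint boxes $O_j\times Q_j'$ of free points. Apply Lemma 3(a) and formula (2). The orbits leaving these boxes form the required chimneys. ∎

## 3. Removing a chimney

Proposition 2 follows by induction from Lemma 4 and the next statement.

**Proposition 5.** *If chimneys $E_1,\dots,E_m$ carry $Z$, then $f$ can be changed, keeping its index $\le n$, so that $m-1$ chimneys carry the bad set.*

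We will split $E_1$ into thin chimneys and prolong each of them until its core rises above its bad points. Lemma 3(b) then empties them.

### Step 1. Sheets

Write the box of $E_1$ as $O\times Q'\times[0,4]$, with coordinates $(b,v,z)$ and $Q'\subset\mathbb R^{n-1}$. By Lemma 3(a), assume that its bad points lie in $\{z<1\}$. Let $O^*\subset\operatorname{int}O$ be their projection.

The embedding $E_1$ extends to a proper embedding
$$O\times Q'\times[0,\infty)\times\mathbb R^i\longrightarrow O\times\operatorname{int}W$$
along which $f\to+\infty$. To see this, trivialise the upper end of $W$ by a vector field tangent to the leaves, and truncate at a high level. In one fibre, $E_1$ is then a tubular neighbourhood of a disc of codimension $n$. Lemma 1 and the uniqueness of tubular neighbourhoods make it standard, and the standard one extends. Isotopy extension gives the extension over the contractible set $O$.

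For $p=(b,v)$, call the image $C_p$ of $p\times[0,\infty)\times\mathbb R^i$ a *sheet*. Its part $\{z\le4\}=C_p\cap E_1$ is its *neck*. Sheets are pairwise disjoint and contractible, and have codimension $n-1\geq3$.

Call a compact set $P\subset\operatorname{int}(O\times Q')$ *ample* if the projection of its interior contains $O^*$. We will repeatedly use the following consequence of compactness.

> Any open condition on $p$ that is dense for each fixed $b$ can be imposed by shrinking an ample set to a smaller ample set.

Choose an ample $P$ whose sheets miss the central sections of the cores of $E_2,\dots,E_m$. By Lemma 3(a), we can replace these chimneys by thinner ones whose entire cores miss those sheets. By (T), arrange that the critical sets over $O$ are finite.

Choose a guide $X$ for $A=\bigcup E_j$. Choose $c$ larger than all values of $f$ on its zero set $\Sigma$. The backward flow shrinks $E_j\cap\{f\le c\}$ to the core of $E_j$, and the flow preserves the leaves of $E_1$. Replacing the sheets by their images under $\varphi_r$, with $r$ large, we obtain
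$$C_p\cap E_j\cap\{f\le c\}=\emptyset\qquad(p\in P,\ j\ge2).\tag{3}$$

### Step 2. Index at most one on the sheets

We construct a $C^2$ family $F$ such that
$$F\ge f,\qquad F=f\ \text{ on }\Sigma,\qquad XF>0\ \text{ off }\Sigma.\tag{4}$$
We also arrange that, for $p$ in a smaller ample set, **every critical point of $F|C_p$ in $\{F\le c\}$ has index $\le1$.**

Conditions (4) give $dF=df$ and $\operatorname{Hess}(F-f)\ge0$ on $\Sigma$. So $F$ has the same critical points as $f$, with no larger indices, and the chimneys remain chimneys.

*Windows.* For $(b_0,t_0)\in\operatorname{int}O\times\mathbb R$, the zeros over $b_0$ at level $t_0$ consist of a compact subset of the cores and finitely many other points. They have a neighbourhood $\Omega$ with a map $y$ as in the definition of a guide. We use the tube coordinate near the cores, and take the other components of $\Omega$ disjoint from the cores.

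For a small compact neighbourhood $R=B_0\times[t_-,t_+]$ of $(b_0,t_0)$, every complete orbit in $\{(b,f)\in R\}$ lies in $\Omega$. Indeed, as $R$ shrinks, any limit of such orbits lies in a single level and so consists of zeros. Call such an $R$ a *window*.

Choose smooth functions $\tau_0\le\tau_1\le\dots\le\tau_l$ on $B$ as follows. The function $\tau_0$ is less than $f$ on all sheets, and $\tau_l=c$ near $O^*$. The closure of the region strictly between two consecutive graphs lies in the interior of a window. Such functions are obtained by repeatedly adding small multiples of the members of a fine partition of unity.

Suppose $F$ satisfies (4) and has the desired property on $\{F\le\tau\}$, where $\tau=\tau_j$. This holds initially with $F=f$. We pass to $\tau'=\tau_{j+1}$, using the corresponding window $R$.

*Choice of carrier.* Let $S=\{(b,F)\in R\}$, and let $K$ be the compact set of points whose forward orbit stays in $S$. A complete orbit in $S$ runs between zeros, where $F=f$. So it lies in $\{(b,f)\in R\}$, and hence in $\Omega$. It follows that $\varphi_r(K)\subset\Omega$ for large $r$. Pulling back $(\Omega,y)$ by $\varphi_r$, we may assume $K\subset\Omega$.

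The compact set $S\setminus\Omega$ flows above the level $t_+$ in uniform time. So a suitable nonincreasing function of $F\circ\varphi_r$ gives a function $\beta$ with
$$0\le\beta\le1,\qquad \beta=1\text{ near }K,\qquad X\beta\le0,\qquad S\cap\operatorname{supp}\beta\subset\Omega .$$
Put $Y=\{y=0\}$ and $Y_0=Y\cap S\cap\operatorname{supp}\beta$.

A critical point of $F|Y$ is a zero of $X$. It is in fact a critical point of $f$: at a core point, $Y$ agrees with $U$, and $dF=df$ vanishes on the leaf. There are therefore only finitely many in each fibre.

Apply Sard's theorem to the function $v$ on $Y$ and on $Y\cap\{F=\tau\}$. Their fibre dimensions are at most $n$ and $n-1$, so $C^2$ regularity suffices. We can thus shrink $P$ so that:

* each $C_p$ is transverse to $Y$ along $Y_0$, and so $C_p\cap Y$ has dimension $\le1$ there;
* $F|(C_p\cap Y)$ has no critical point in $Y_0\cap\{F=\tau\}$.

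By compactness, for some $\eta>0$ the differential of $F|(C_p\cap Y)$ is uniformly bounded away from zero on $Y_0\cap\{\tau-\eta\le F\le\tau\}$.

*The modification.* Choose diffeomorphisms $\lambda_b(t)=t-\mu(b,t)$ of $\mathbb R$ such that:

* $\mu\ge0$ is supported in $\operatorname{int}R\cap\{t\ge\tau-\eta\}$;
* $\lambda_b(\tau'(b))\le\tau(b)$;
* $\mu$ and $\partial_t\mu$ are as small as we wish on $\{t\le\tau\}$.

To obtain them, first push $\tau'$ very close to $\tau$ within $\{t\ge\tau\}$, and then make a small push across $\tau$.

Let $\chi(0)=1$, $\chi'<0$ on $[0,1)$, and $\chi=0$ on $[1,\infty)$. Put
$$\gamma=\mu(b,F)\,\beta,\qquad G=F-\gamma\,\chi(|y|^2/\delta),\qquad F'=\lambda_b^{-1}\circ G.$$
We have $G\ge\lambda_b\circ F$, with equality on $\Sigma$. Off $\Sigma$,
$$XG=(1-\beta\chi\,\partial_t\mu)\,XF-\mu\,X(\beta\chi)>0 .$$
So $F'$ satisfies (4). Also $\{F'\le\tau'\}\subset\{G\le\tau\}$. It remains to show that, for small $\delta$, the function $G|C_p$ has index $\le1$ on $\{G\le\tau\}$.

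Suppose not, and take offending critical points as $\delta\to0$. By the inductive hypothesis they lie in the support of $G-F$. A subsequence therefore converges to a point $w\in Y_0\cap C_p$. Near $w$, the sheets have coordinates $(u,y)$, where $u$ has at most one component.

If $F(w)\le\tau$, then $\partial_uG=\partial_uF-\chi\,\partial_u\gamma$ is nonzero near $w$, by the smallness of $\mu$. This is a contradiction.

If $F(w)>\tau$, then $\gamma\chi\ge F-\tau$ stays away from zero. Hence so do $\gamma$ and $-\chi'$. The equation $\partial_yG=0$ now gives $|y|=O(\delta)$. Consequently
$$\partial_y^2G=-2\gamma\chi'\,\delta^{-1}\,\mathrm{Id}+O(1).$$
This is positive definite, so the index is at most $1$, again a contradiction. The induction is complete.

Shrink $P$ so that it lies over $\{\tau_l=c\}$ and its sheets contain no critical point of $F$. Replace $F$ by a smooth $C^2$-approximation. Shrink $P$ again so that $c$ is a regular value of $F$ on its sheets. From now on we use only open properties: the index bounds, the fact that the chimneys carry the bad set, property (3) for $F$, and the fact that all cores and critical points lie below $c$.

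### Step 3. Completing the sheets

Put $L_b=F_b^{-1}(c)$. On $\{F\ge c\}$ choose a vector field $X'$ with $X'F=1$. Take it tangent to $\partial W$, to the leaves of all chimneys and, near the level $c$, to the sheets of $P$. It identifies $\{F_b\ge c\}$ with $L_b\times[c,\infty)$. In particular, $L_b\subset W$ is a homotopy equivalence. The chimneys meet $L_b$ in tubular neighbourhoods of spheres of codimension $n$, so removing them does not change $\pi_1L_b$.

Fix $p=(b,v)\in P$. Let $C^0$ be the component of $C_p\cap\{F\le c\}$ that meets the neck. Then $T=C^0\cap L_b$ is an orientable $i$-manifold.

Suppose we are given disjoint circles in $T$ outside the neck. They are null-homotopic in $C_p$, and hence in the complement of the chimneys in $L_b$. Since $d\ge5$ and $i\le d-3$, they bound disjoint embedded discs in that complement, which meet $T$ only along their boundaries and leave it normally. Let $\Gamma$ be the union of these discs.

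A normal framing of a circle in $T$ extends to an $(i-1)$-frame normal to its disc, because $V_{i-1}(\mathbb R^{d-2})$ is simply connected. So we can perform ambient surgery on $T$ arbitrarily near $\Gamma$. Place the trace in $L_b\times[c,c+1]$, and continue upwards as a product. Together with $C^0$, this gives a *completed sheet* $\hat C$. It contains the neck. Above the level $c$, the function $h_0=F|\hat C$ has one critical point of index $2$ for each circle, and no others.

On $\hat C$, write $\{z\ge3\}$ for the complement of the part $\{z<3\}$ of the neck, and use similar notation for other values.

**Claim.** *The circles can be chosen so that $h_0$ starts a path of functions $h_s$ on $\hat C$, constant outside a compact set, with these properties.*

* (P1) *Each $h_s$ has index $\le2$.*
* (P2) *On each leaf of the neck, $h_s$ has exactly one critical point, a nondegenerate minimum.*
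* (P3) *$h_1$ has no critical point in $\{z\ge3\}$, and its leafwise minimum value has positive $z$-derivative at $z=3$.*

*Proof.* On the neck write $h_0=a(z)+|y|^2$. Lower $a$ within $(2,4)$ until $a'(3)>0$ and $a(3)$ is smaller than every other value on $\{z\geq3\}$. A lowering can be cut off arbitrarily near $y=0$ without violating (P2). Perturb the function to be Morse on $\{z\ge3\}$.

Now $C^0\cap\{z\ge3\}$ is a small half-ball followed by a connected cobordism with product side $\{z=3\}$. This cobordism has only handles of index $0$ and $1$.

Suppose $i\ge2$. Cancel all the $0$-handles using (M). The top of the cobordism is then a connected sum of $D^i$ with copies of $S^1\times S^{i-1}$, one for each remaining $1$-handle. Choose disjoint circles geometrically dual to the belt spheres. Since the neck is a collar, we can take them outside it. The new $2$-handles then cancel the $1$-handles by (M).

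Suppose $i\le1$. Use all the circle components of $T$. Since $C^0$ is an interval or a planar surface, the completed cobordism is $D^i\times I$. Take the linear path, relative to its boundary, to a function without critical points. Here (P1) is automatic. ∎

*Making the completions disjoint.* A choice of $(v,\Gamma)$ at $b$, with $(b,v)\in\operatorname{int}P$, extends by isotopy over a small closed ball about $b$. Call this a *patch*.

The Claim holds in a smooth family over a patch. Identify its completed sheets with the central one, preserving the neck leaves and preserving $F$ outside a compact set. Then first move $b$ to the centre and afterwards follow the central path.

Given $b\in O^*$ and finitely many patches, there is a patch centred at $b$ whose set $T\cup\Gamma$ is disjoint from theirs. Indeed, a generic new $v$ gives a sheet that misses the old sheets. It also misses the old discs, because $n-1\ge3$. Generic new discs then miss all the old sets $T\cup\Gamma$.

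So we can successively choose $2^k$ finite collections of patches, each covering a neighbourhood of $O^*$, such that patches from different collections are disjoint. Cover $O^*$ by the slightly enlarged cubes of a fine grid. Colour them with $2^k$ colours so that cubes of the same colour are disjoint. Over a cube of a given colour, use one patch from the corresponding collection. Performing the surgeries close enough to the discs, we obtain:

> cubes $O_j$ whose interiors cover $O^*$, and pairwise disjoint families of completed sheets $\hat C_j$ over $O_j$, with paths satisfying (P1)–(P3). They miss $E_2,\dots,E_m$ and the critical points of $F$.

Give the $\hat C_j$ disjoint thin tubular neighbourhoods that miss $E_2,\dots,E_m$ and are $X'$-invariant at high levels. By (P3) each completed sheet is a half-space, so these neighbourhoods are trivial. Denote the normal coordinate by $v\in\mathbb R^{n-1}$. Over the neck, take it to be a translate of the old coordinate $v$, and let the tubular projection preserve $z$.

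### Step 4. Realising the paths

We work near one $\hat C_j$. Choose $c_1$ large, so that the support of the path and all its critical and leafwise critical points lie in $\{h_0<c_1\}$, and so that $h_s<c_1$ there. Replace $h_s$ by $h_s-\Lambda s\,\zeta(h_s)$. Here $\zeta$ is nonincreasing, equals $1$ on $(-\infty,c_1]$, and vanishes near $+\infty$. This preserves (P1)–(P3). For large $\Lambda$ it gives $\partial_sh_s<0$ on $\{h_0\le c_1\}$.

Choose cubes $O_j'\subset\operatorname{int}O_j$ whose interiors still cover $O^*$. Let $\rho$ be a product of cut-offs in $b$ and $z$. Take it to be $1$ for $b\in O_j'$ and $z\ge5/2$, and $0$ near $\partial O_j$ and on $\{z\le2\}$. For $u\in\hat C_j$, put $H_\sigma(u)=h_{\sigma\rho(u)}(u)$.

Each $H_\sigma$ has index $\le2$, by (P2) on the neck and by (P1) elsewhere. Its critical points lie in $\{h_0<c_1\}$. With $\chi$ as in Step 2, define
$$F'(u,v)=F(u,v)+H_{\chi(|v|^2/\delta)}(u)-H_0(u).$$

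*For small $\delta$, every critical point of $F'$ in the support of $F'-F$ has index $\le3$.*

To prove this, take a sequence of such points with $\delta\to0$. Pass to a subsequence with $u\to u_0$ and $\chi\to\sigma$. Then $u_0$ is a critical point of $H_\sigma$. Also
$$0=\partial_vF'=\partial_vF+\alpha v,\qquad\text{where}\quad \alpha=2\rho\,(\partial_sh_s)\,\chi'/\delta\ge0 .$$

Suppose $\alpha$ is bounded along a subsequence. Then $\partial_vF(u_0,0)=0$ and $\rho\chi'\to0$. So either $\sigma=0$, or $\rho$ and $d\rho$ vanish at $u_0$. In both cases $dh_0=dH_\sigma=0$ at $u_0$. This makes $u_0$ a critical point of $F$, which is impossible. Hence $\alpha\to+\infty$.

Take a hyperplane in $\mathbb R^{n-1}$ orthogonal to $v$. On it, the Hessian of $F'$ is $\alpha\,\mathrm{Id}+O(1)$. The mixed terms between this hyperplane and $T\hat C_j$ are $O(1)$. On $T\hat C_j$, the Hessian tends to $\operatorname{Hess}H_\sigma$. The number of positive eigenvalues is therefore eventually at least
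$$(n-2)+(i+1-2)=(d+1)-3 .$$
This proves the assertion.

Since $n\ge4$, no bad points are created. Make this change for every $j$. It does not affect $E_2,\dots,E_m$ or $E_1\cap\{z\le1\}$.

### Step 5. Emptying the chimney

Over $O_j'$, the restriction $F'|\hat C_j=H_1$ satisfies (P2) and (P3). Write it as $a(z)+|y|^2$ on the neck. Extend $\partial_z/a'(z)$ from a neighbourhood of $\{z=3\}$ to a vector field $\xi$ on $\{z\ge3\}$ with $\xi F'=1$. Flowing the leaf $\{z=3\}$ along $\xi$ continues the family of leaves, and their minimum values tend to $+\infty$.

Stop when these minima exceed $m_0+2$, where $m_0$ is the maximum of $F'$ on the core of $E_1\cap\{z\le1\}$. Thicken slightly in the $v$-direction. This gives disjoint chimneys $\hat E_j$ over $O_j'$, whose leaves for $z\le1$ are leaves of $E_1$.

Apply Lemma 3(a) in $E_1\cap\{z\le1\}$, using the boxes $O_j'\times Q'\times[0,1]$. This moves its bad points into the interiors of the $\hat E_j$, with values below $m_0+1$. The change preserves the leaf condition, so the $\hat E_j$ remain chimneys. Lemma 3(b) removes all their bad points.

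This proves Proposition 5, and with it Proposition 2 and Theorem B. ∎

## 4. Destabilisation

Now let $d\ge6$. Put $\mathcal H=BC(M)$ and $\mathcal H'=BC(M\times I)$. These spaces classify bundles of trivial $h$-cobordisms. Stabilisation takes a cobordism $W$ on $M$ to $W\times I$, regarded as a cobordism on $M\times I$ with corners rounded. We must prove
$$\pi_k(\mathcal H',\mathcal H)=0\qquad\text{for }1\le k\le d-4.\tag{5}$$

### Splitting fields

We use a model that needs no rounding. Let $u\ge0$ be a proper function on $M\cup(\partial M\times[0,\infty))$, with critical values less than $1$ and $\{u\le1\}\cong M$. Model the trivial cobordism as $\{t\ge0,\ u+t\le2\}$. Call $\{t=0\}\cup\{u+t\le1\}$ its *base*. The slab $\{1\le u+t\le2\}$ is a copy of $M\times I$.

Bundles are trivialised near the base, and their transition maps preserve $u+t$ near the top. Functions equal $u+t$ near the base, and on the slab they are as in Theorem B, with values in $[1,2]$. The stabilisation of a cobordism with function $(W,g)$ is
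$$V=\{g+s^2\le2\}\subset W\times\mathbb R,\qquad f=g+s^2 .$$

Conversely, let $(V,f)$ be a cobordism on $M\times I$ with a function. A *splitting field* is a vector field $\nu$ on $V$, equal to $\partial_s$ near the base, such that
$$\nu\nu f>0\quad\text{wherever}\quad\nu f=0 .$$
This is an open condition on $(f,\nu)$. Let $\mathcal S(f)$ be the space of splitting fields.

Every orbit of $\nu$ meets the hypersurface $W=\{\nu f=0\}$ at most once. It does meet $W$: otherwise its limit set in the descending direction would contain an orbit on which $f$ is constant. So $\nu$ identifies $(V,f)$ with the stabilisation of $(W,g=f|W)$, through the coordinate $s=\pm\sqrt{f-g}$. The critical points of $g$ and $f$ coincide and have the same indices.

A sphere $\sigma:\partial D^k\to\mathcal S(f)$ whose cobordisms $W$ are trivial thus destabilises the constant bundle $D^k\times V$ over $\partial D^k$. We write $\omega(\sigma)\in\pi_k(\mathcal H',\mathcal H)$ for its class. For $k\geq2$, $\omega$ is a homomorphism on $\pi_{k-1}\mathcal S(f)$.

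**Proposition 6.** *Let $f$ have index $\le3$ and finitely many critical points.*

*(a) The space $\mathcal S(f)$ is $(d-6)$-connected.*

*(b) The map $\omega$ vanishes for $k=d-4$.*

*Proof of (5) from Proposition 6.* Represent a class by a bundle $W_b$ over $\partial D^k$, together with an extension $V_b$ of its stabilisation over $D^k$. By Theorem B, choose functions $g_b$ of index $\le3$ on $W_b$. By Theorem B again, extend $g_b+s^2$ to functions $f_b$ of index $\le3$ on $V_b$. Trivialise the bundle $V_b$. By (T), perturb the $f_b$ to have finite critical sets.

We have splitting fields $\nu_b$ over $\partial D^k$. By openness, we may take them in a finite-dimensional affine space of vector fields. We extend them by a variant of Weiss's microfibration argument [We].

For $j=0,\dots,k$ we construct a finite collection $\mathcal P_j$ of pairs $(A,K)$. The compact sets $A$ have interiors covering $D^k$. Each $K$ is a nonempty compact polyhedron of vector fields, contained in $\mathcal S(f_b)$ for every $b\in A$, and containing $\nu_b$ for $b\in A\cap\partial D^k$. The collection $\mathcal P_0$ exists by (a) and openness.

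Given $\mathcal P_j$ and a point $b$, consider the union of the polyhedra $K'$ with $(A',K')\in\mathcal P_j$ and $b\in A'$. Choose a polyhedron $K\subset\mathcal S(f_b)$ containing this union. If $j\le k-2$, use (a) to make the $j$-skeleton of the union null-homotopic in $K$. Choose a small neighbourhood $A$ of $b$ that meets only those $A'$ which contain $b$. Finitely many such pairs form $\mathcal P_{j+1}$.

Triangulate $D^k$ so finely that each $j$-simplex lies in some $A$ from $\mathcal P_j$. Inductively, $\nu$ extends over the $(k-1)$-skeleton, mapping each simplex into the corresponding $K$. For a $k$-simplex $\Delta$, the set $\nu(\partial\Delta)$ then lies in $\mathcal S(f_b)$ for *all* $b\in\Delta$.

Deforming the functions over $\Delta$ to a constant family shows that the relative class of $\Delta$ is $\omega(\nu|\partial\Delta)$. It vanishes by (a) if $k\le d-5$, and by (b) if $k=d-4$. So the destabilisation extends over every simplex. ∎

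### Proof of Proposition 6(a)

For a regular value $a$, let $\mathcal S_a$ be the space of splitting fields on $V_a=\{f\le a\}$.

Away from critical points, a splitting field determines a hypersurface $W$ that is transverse to the levels and separates a positive side from a negative side. Conversely, the fields that determine a given hypersurface and given sides form a nonempty convex set, and they can be glued by partitions of unity. In a slab without critical points, such a hypersurface is just an isotopy of hypersurfaces in one level.

So $\mathcal S_{a'}\to\mathcal S_a$ is a weak equivalence if $[a,a']$ contains no critical value. Also $\mathcal S_a$ is weakly contractible for $a$ close to $1$.

For a point of $\mathcal S_a$, put $L=f^{-1}(a)$ and $L_0=W\cap L$. Let $\operatorname{Emb}^+$ denote embeddings equipped with a nowhere tangent vector field. The positive normal of $L_0$ defines a map
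$$\operatorname{Emb}(A,L_0)\longrightarrow\operatorname{Emb}^+(A,L).\tag{6}$$

**Lemma 7.** *If $A$ is a compact manifold of dimension at most $q\le2$, then (6) is $(d-3-q)$-connected.*

*Proof.* The level $L$ is the double of $W_a=\{g\le a\}$ along $L_0$. Perturb $g$ to a Morse function and turn it upside down. Its handles then have index $\ge d-2$, so $(L,L_0)$ is $(d-3)$-connected. Thus $\operatorname{Map}(A,L_0)\to\operatorname{Map}(A,L)$ is $(d-3-q)$-connected.

By general position, $\operatorname{Emb}(A,L_0)\to\operatorname{Map}(A,L_0)$ is $(d-2q-1)$-connected. Likewise $\operatorname{Emb}^+(A,L)\to\operatorname{Map}(A,L)$ is $(d-2q)$-connected. The lemma follows, since $d-2q-1\ge d-3-q$. ∎

We now cross a critical level. Let $\nu_z$, $z\in\partial D^j$, be splitting fields defined up to slightly above it. Suppose the family is null-homotopic below it. For $j\le d-5$, we show that it is null-homotopic above it. This proves (a) by induction. We describe the case of one critical point $p$. For several, take disjoint unions.

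*Normalisation near $p$.* Choose coordinates in which $f=f_0(x)+|y|^2$, where $x$ has at most three components and $\operatorname{Hess}f_0(p)\le0$. Let $e_z$ be the normalised $y$-component of $\nu_z(p)$. The Hessian of $f$ is positive along the segment from $\nu_z(p)$ to $e_z$.

Deform $\nu_z$ linearly to $\nu_z+\kappa(r)(e_z-\nu_z)$. Here $r$ is the distance to $p$, and $\kappa$ is a cut-off with small support, equal to $1$ near $0$, with $|r\kappa'|$ small. Since
$$\nu\nu f=\operatorname{Hess}f(\nu,\nu)+df(D_\nu\nu)\qquad\text{and}\qquad |df|=O(r),$$
this is a deformation through splitting fields. So assume $\nu_z=e_z$ on a ball about $p$. There $W_z=\{y\cdot e_z=0\}$. The vectors $e_z$ lie in a sphere of dimension $\ge d-2$, so we can extend them over $D^j$.

*The obstruction.* Choose gradient-like fields $X_z$, $z\in D^j$, equal to $\nabla f_0+y\,\partial_y$ on a smaller ball. Take them tangent to $W_z$ for $z\in\partial D^j$, and tangent to $\{t=0\}$ and $\{s=0\}$ near the base. Choose regular values $a<f(p)<a'$ so close to $f(p)$ that the ascending and descending sets of $p$ between them lie in that ball.

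The descending set meets $L=f^{-1}(a)$ in the interior of a compact codimension-zero submanifold $A$ of $L\cap\{y=0\}$, contained in the ball. We have $\dim A\le2$.

The null-homotopy below $p$ gives hypersurfaces $L_z\subset L$ for $z\in D^j$. Trivialise the family of pairs $(L,L_z)$. Then $(A,e_z)$ defines an element of the $j$th relative homotopy set of (6). By Lemma 7 this element is trivial.

*The extension.* We can therefore isotope the $L_z$, relative to $\partial D^j$, until they contain $A$ with positive normal $e_z$. By uniqueness of tubular neighbourhoods, we can also make them equal to $\{y\cdot e_z=0\}$ near $A$. Perform this isotopy in the levels just below $a$.

Transport $L_z$ and its two sides upwards by $X_z$. Near the ascending and descending sets, this flow preserves the sign of $y\cdot e_z$. So the transported hypersurface fits together with $\{y\cdot e_z=0\}$ to form a smooth hypersurface up to the level $a'$. For $z\in\partial D^j$ it is the given $W_z$. Convexity now supplies the splitting fields. ∎

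### Proof of Proposition 6(b)

Put $k=d-4\ge2$. We first treat a single $3$-handle attached last.

**Lemma 8.** *Let $W'$ be a cobordism on $M$ with stabilisation $V'$. Let $x_z$, $z\in D^k$, be attaching maps for a $3$-handle on $V'$. Suppose that over $\partial D^k$ they are stabilisations of attaching maps that turn $W'$ into a trivial cobordism. Then the family $V'\cup_{x_z}h^3$ represents zero in $\pi_k(\mathcal H',\mathcal H)$.*

*Proof.* Apply Lemma 1 to the cocore of the $3$-handle. It gives the following fact.

> $(*)$ If $W'\cup_xh^3$ is trivial, then $W'=W''\cup h^2$, where $W''$ is trivial and the belt sphere of $h^2$ meets $x$ transversely in one point.

Let $L_0'\subset L'$ be the top boundaries of $W'$ and $V'$. Since $L'$ is the double of $W'$, fact $(*)$ shows that removing two $2$-discs from its interior leaves $\operatorname{int}L_0'\times\mathbb R$. As $k+4<d+1$, we may assume that the attaching spheres lie in this product.

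Let $\bar x_z:S^2\to L_0'$ be their projections. Let $e_z$ be the normal framing vector that equals $\partial_s$ over $\partial D^k$. We have $\dim(D^k\times S^2)=d-2$. So general position, relative to $\partial D^k$, gives the following.

* Every $\bar x_z$ is an immersion.
* It is an embedding except at finitely many parameters. At each of these it has one double point, with independent tangent planes.
* Modulo the tangent plane, $e_z$ is nowhere a negative multiple of the vertical vector, except at finitely many other parameters.

Away from these exceptional parameters, rotate $e_z$ to the vertical and scale the heights to zero. This deforms $x_z$ to a stabilised attaching map without changing $\bar x_z$. So it suffices to treat an arbitrarily small disc about one exceptional parameter $z_0$. The nearby destabilised cobordisms are trivial, because the complement of the exceptional set is connected.

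We claim that $(*)$ provides a belt sphere meeting $\bar x_{z_0}$ transversely in exactly one point, which is not a double point. If $\bar x_{z_0}$ is embedded, this is immediate.

Otherwise, separate its two sheets inside a small ball. This gives an embedding $x'$ isotopic to nearby $\bar x_z$. Apply $(*)$ to $x'$. The ball is a regular neighbourhood of a short arc joining the two sheets. The belt sphere has codimension $2$, so generically it misses that arc. An ambient isotopy preserving $x'$ then moves it off the whole ball. This proves the claim.

Scale the heights to be small, and take the parameter disc small. Then every $x_z$ meets the stabilised belt sphere transversely in one point. Cancel the two handles in the whole family.

In detail, straighten the attaching sphere near the intersection point and push the rest of it out of the $2$-handle. The two handles then form a disc bundle over a half-disc, attached along its flat face. Shrinking the half-disc deforms the cobordism to the stabilisation of $W''$. These choices form contractible spaces. So over the boundary of the parameter disc we may use the stabilisation of the same cancellation in $W'\cup h^3$. The family is thereby deformed, as a relative family, to a constant one. ∎

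Now let $\sigma:\partial D^k\to\mathcal S(f)$. By openness, assume that $f$ is Morse with distinct critical values. The base point of $\sigma$ exhibits $(V,f)$ as the stabilisation of some $(W,g)$. Fix a Morse–Smale gradient for $g$, and use its stabilisation on $V$.

We show, by descending induction on the regular value $a$, that
$$\omega\ \text{ vanishes on }\ \ker\big(\pi_{k-1}\mathcal S(f)\to\pi_{k-1}\mathcal S_a\big).$$
For $a=2$ this is trivial. For $a$ near $1$ it is statement (b).

Let $[a,a']$ contain one critical value, belonging to a point $p$, and let $\sigma$ be trivial in $\mathcal S_a$. If $p$ has index $\le2$, then Lemma 7 applies with $q\le1$. The proof of (a) then works for $j=k$. So $\sigma$ is trivial in $\mathcal S_{a'}$, and the inductive hypothesis applies.

Suppose $p$ has index $3$. Normalise $\sigma$ near $p$ as above, so that $A$ is the attaching $2$-sphere. A family of Morse functions with constant distinct critical values over a disc is trivial. So the null-homotopy on $V_a$ identifies the lower parts with the fixed pair $(V_a,W_a)$.

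Rotate the $y$-coordinates, over $D^k$, so that $e_z$ becomes $\partial_s$. Then $\sigma|V_{a'}$ is obtained by attaching a $3$-handle to $V_a$ along maps $x_z$, $z\in D^k$. These maps are stabilised over $\partial D^k$, and at the base point $x_z$ is the original attaching map.

The descending manifolds of the higher critical points meet $L$ in a compact set $K\subset L_0$. It is a finite union of manifolds of dimension $\le2$. By the Morse–Smale condition it misses the original attaching sphere. We have
$$(k-1)+2+2<d\qquad\text{and}\qquad k+2+2<d+1 .$$
So we can move the $x_z$ off $K$, first within $L_0$ over $\partial D^k$, and then within $L$ over $D^k$. The base point stays fixed.

The higher handles can now be attached independently of $z$. This gives a family of Morse cobordisms over $D^k$, with constant critical values, that is destabilised over $\partial D^k$. Trivialising it gives a class $\sigma'\in\pi_{k-1}\mathcal S(f)$ with the same restriction to $V_{a'}$ as $\sigma$. By the inductive hypothesis, $\omega(\sigma)=\omega(\sigma')$.

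In the family defining $\sigma'$, the handle of $p$ misses all the higher handles, so it can be attached last. Lemma 8, with $W'$ obtained from $W$ by omitting that handle, gives $\omega(\sigma')=0$.

This proves Proposition 6(b), hence (5) and Theorem A. ∎
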